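# The volume of Einstein limits of immortal Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feldman, Ilmanen and Ni conjectured that for an immortal Ricci flow on a closed $n$-manifold, $g(t)/t$ subconverges to a negative Einstein metric that carries all of the asymptotic volume $\lim \operatorname{Vol}(g(t))/t^{n/2}$. We prove this, up to diffeomorphisms, for Type III flows in every dimension. We also prove it when the rescaled curvature is bounded in $L^{n/2}$ and the rescaled scalar curvature in $L^q$, $q>n/2$. In dimension four the scalar curvature bound alone is enough. Nothing is assumed about diameter or injectivity radius.

For an arbitrary immortal flow, we bound the lost volume by the codimension two content of the set where local covers degenerate. The proof is a Bochner argument for a function that counts short loops. Without a curvature hypothesis the conjecture remains open.

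---

Along an immortal Ricci flow on a closed manifold $M^n$, the scaled volume $\operatorname{Vol}(g(t))/t^{n/2}$ decreases to a limit $\tilde V_\infty$. Feldman, Ilmanen and Ni [FIN] introduced the expander entropy $\mathcal W_+$ and showed that it stays bounded exactly when $\tilde V_\infty>0$. Their Conjecture 1.6 asserts that $g(t)/t$ subconverges on an open set to a negative Einstein metric of volume $\tilde V_\infty$, whose completion is singular only in codimension at least four.

Bamler [B1, §2.8] has since shown that every noncollapsed blowdown is Einstein away from a set of codimension four. This leaves the volume identity. The collapsed part might consist of very many balls of very small volume, and it might even be all of $M$.

In §1 we prove the conjecture under each of the three hypotheses in the abstract (Theorem 1.1), and we bound the lost volume for every immortal flow (Theorem 1.4). Both results come from a noncollapsing inequality for a single metric (Theorem 1.2), which is proved in §2. In §3 we estimate the error term of that inequality by curvature integrals.

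The three-dimensional picture is due to Hamilton [H], Perelman [P] and Bamler [B2]. Kähler–Ricci flows on minimal manifolds of general type converge by [Ts, TZ]. Fang, Zhang and Zhang treated four-manifolds with negative Perelman invariant, assuming bounded sectional curvature [FZZ1] or bounded Ricci curvature [FZZ2]. Their method is the Gauss–Bonnet argument of Cheeger and Tian [CT], which is special to that dimension. Ozuch [O] recently bounded the energy of Ricci-flat bubbles in the collapsed part of a four-dimensional flow. In general dimension the closest result is that of Huang [Hu], who excludes collapse for Type III flows with $\operatorname{diam}=O(\sqrt t)$ and $t\mu_+'(t)\to0$.

Huang's theorem is a flow version of Rong's noncollapsing theorem for negative Ricci curvature [R]. Both use the subharmonicity of the volume of the orbits of commuting Killing fields, as do Lott [L] and Naber and Tian [NT], and we use it too. With bounded diameter there is one global symmetry structure, and the maximum principle applies. Without that bound the rank of the symmetry varies from place to place. The new step here is to replace the orbit volume by the length of the $N$-th shortest loop, averaged over $\log N$, which does not depend on a choice of rank.

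We fall short of the full conjecture. Our estimate says nothing about a collapsed part fibred by small, nonflat, almost Ricci-flat manifolds. Also, convergence is always understood after pulling back by diffeomorphisms, as in [FIN, Theorem 1.3] and [B1].

## §1 Long-term behavior

Let $g(t)$, $t>0$, be a Ricci flow on a closed connected manifold $M$ of dimension $n\ge3$. Put $s=\log t$ and $\tilde g(s)=g(t)/t$. Along the flow, curvatures and volumes will refer to $\tilde g$. Set
$$E=Rc+\tfrac12\tilde g,\qquad S=\operatorname{tr}E=R+\tfrac n2 .$$
With $\square=\partial_s-\Delta$ we have
$$\partial_s\tilde g=-2E,\qquad \partial_s\,dv=-S\,dv,\qquad \square S=2|E|^2-S. \tag{1.1}$$
The maximum principle gives $S\ge0$, and so $\int_0^\infty\!\int_M S\,dv\,ds<\infty$.

An *Einstein limit* of $\tilde g(s_j)$ is a smooth manifold $(X,g_X)$ with $Rc=-g_X/2$, together with embeddings $\Phi_j$ of an exhausting sequence of open subsets of $X$ into $M$. We require that $\Phi_j^*\tilde g(s_j)\to g_X$ in $C^\alpha_{\rm loc}$ for some $\alpha>0$. The manifold $X$ may be empty, incomplete or disconnected. A function $a(s)\ge0$ is *bounded in the mean* if $\liminf_{T\to\infty}T^{-1}\int_0^Ta\,ds<\infty$.

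**Theorem 1.1 (No loss of volume).** *Assume one of the following.*

*(a) The flow is Type III, that is, $|Rm|$ is bounded for $s\ge0$.*

*(b) $n\ge4$, and $\int_M(|Rm|^{n/2}+|R|^q)\,dv$ is bounded in the mean for some $q>n/2$.*

*(c) $n=4$, and $\int_M|R|^q\,dv$ is bounded in the mean for some $q>2$.*

*Then there are $s_j\to\infty$ and an Einstein limit $X$ of $\tilde g(s_j)$ with*
$$\operatorname{Vol}(X)=\tilde V_\infty .$$
*The metric completion of each component of $X$ adds only a locally finite set of points. In case (a), every sequence $s_j\to\infty$ has such a subsequence, the convergence is smooth, and $X$ is complete.*

Case (c) includes all four-dimensional flows with $R_{g(t)}\le C/t$. Every immortal three-dimensional flow satisfies (a), by [B2]. In all three cases, [FIN, Proposition 1.4] becomes
$$\lim_{t\to\infty}\mathcal W_+=-\log\operatorname{Vol}(X)+\tfrac n2(1+\log4\pi).$$
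So bounded entropy forces a nonempty Einstein limit.

Theorem 1.1 will follow from two estimates for a single metric. Fix $p>n/2$, and $\alpha\in(0,1)$ with $\alpha<2-n/p$. Constants $C,c$ depend only on $n,p,\alpha$ unless we say otherwise. Let $B_\rho$ be the ball about the origin of $(\mathbb R^n,g_0)$.

A *chart of size $\rho$ at $x$* is a local diffeomorphism $\varphi:B_\rho\to M$ with $\varphi(0)=x$, such that the coordinates are harmonic for the pulled back metric $g$ and
$$\|g-g_0\|_{L^\infty(B_\rho)}+\rho^{2-n/p}\|\partial^2g\|_{L^p(B_\rho)}\le10^{-3}.$$
Let $\hat r(x)$ be the supremum of the sizes of charts at $x$, and $r(x)$ the supremum of the sizes of injective charts. These are the weak harmonic radius of [PWY] and the harmonic radius of [A]. Collapse with bounded curvature makes $r$ small but not $\hat r$. The restriction of a chart to any smaller ball is a chart, so both functions are 2-Lipschitz.

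We recall the standard compactness property [A, PWY]. In charts of a fixed size, metrics subconverge in $C^\alpha$ and weakly in $W^{2,p}$, and their curvatures converge weakly in $L^p$. If $Rc+\kappa g\to0$ in measure, then the limit is Einstein. It is then smooth, with uniform interior estimates when $\kappa$ is bounded.

**Theorem 1.2 (Noncollapsing inequality).** *For all $\lambda,\epsilon\in(0,1]$ there is $\eta=\eta(n,p,\lambda,\epsilon)>0$ such that every closed Riemannian $n$-manifold satisfies*
$$\operatorname{Vol}\{r<\eta\}\le \frac C{\lambda^2}\operatorname{Vol}\{\hat r<\lambda\}+\epsilon\operatorname{Vol}(M)+\frac1\eta\operatorname{Vol}\{|Rc+\tfrac12g|>\eta\}.$$

**Proposition 1.3.** *Let $M$ be closed, let $\lambda>0$, and put $Q=\lambda^{2p}|Rc|^p+\lambda^n|Rm|^{n/2}$. There is $\epsilon_1(n,p)>0$ such that the following hold.*

*(a) If $\int_{B(x,\lambda)}Q\le\epsilon_1\operatorname{Vol}B(x,\lambda)$, then $\hat r(x)\ge c\lambda$.*

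*(b) $\operatorname{Vol}\{\hat r<c\lambda\}\le C\int_MQ$.*

*Remark.* Consider a closed manifold with $Rc=-g/2$ on which the average of $|Rm|^{n/2}$ is at most $K$. The two statements show that $r\ge\eta(n,K)$ on at least half of its volume.

We return to the flow. Since $S/(1+S)$ is concave in $S$, (1.1) gives
$$\frac d{ds}\int\frac S{1+S}\,dv\ge\int\frac{2|E|^2}{(1+S)^2}\,dv-2\int S\,dv .$$
Integrate in $s$, and treat the sets $\{S\le1\}$ and $\{S>1\}$ separately. This yields
$$\int_0^\infty\mathcal E(s)\,ds<\infty,\qquad\text{where }\ \mathcal E(s):=\int_M\min(1,|E|^2)\,dv. \tag{1.2}$$
So the next theorem applies to every immortal flow.

**Theorem 1.4 (The lost volume).** *Let $s_j\to\infty$ with $\mathcal E(s_j)\to0$. A subsequence of $g_j=\tilde g(s_j)$ has an Einstein limit $X$ with*
$$0\le\tilde V_\infty-\operatorname{Vol}(X)\le C\liminf_{\lambda\to0}\ \lambda^{-2}\limsup_{j\to\infty}\operatorname{Vol}_{g_j}\{\hat r<\lambda\}.$$

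*Proof.* The volumes are bounded. Hence, for each $\eta>0$, the set $\{r\ge\eta\}$ is covered by a bounded number of injective charts of definite size. In these charts $E\to0$ in measure. The usual gluing of limit charts [A] and a diagonal argument give an Einstein limit $X$ with the following property:
$$\text{for each }\eta>0\text{ there is a compact }K\subset X\text{ with }\{r\ge\eta\}\subset\Phi_j(K)\text{ for large }j. \tag{1.3}$$
Therefore
$$\tilde V_\infty-\limsup_j\operatorname{Vol}\{r<\eta\}\le\operatorname{Vol}(X)\le\tilde V_\infty .$$
Apply Theorem 1.2, whose last term tends to zero as $j\to\infty$. Then let $\epsilon\to0$, and finally $\lambda\to0$. ∎

We also need the volume comparison of Petersen and Wei [PW], in the version for star-shaped sets (see [Au]). Let $T$ be a union of minimizing segments from $x$, and put $T_\rho=T\cap B(x,\rho)$. Then
$$\operatorname{Vol}T_\lambda\le C\Big(\frac\lambda\rho\Big)^n\operatorname{Vol}T_\rho+C\lambda^{2p}\int_{T_\lambda}|Rc|^p,\qquad0<\rho\le\lambda. \tag{1.4}$$

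*Proof of Theorem 1.1.* **Step 1.** We find $p'>n/2$ and $s_j\to\infty$ such that
$$\mathcal E(s_j)\to0,\qquad\sup_j\int_M(|Rm|^{n/2}+|E|^{p'})\,dv_{g_j}<\infty. \tag{1.5}$$

In case (a), Shi's estimates make $\mathcal E$ uniformly Lipschitz. So $\mathcal E\to0$ by (1.2), and any sequence will do.

Case (c) reduces to case (b). Suppose $\int_0^T\!\int S^q\le CT$ for a sequence of large $T$, with $C$ now depending on the flow. After moving $T$ within $[T/2,T]$, we may assume $\int S\le1$ at time $T$. By (1.1),
$$\frac d{ds}\int S=\int(2|E|^2-S-S^2),$$
so $\int_0^T\!\int|E|^2\le CT$. The Gauss–Bonnet formula
$$\int(|Rm|^2-4|Rc|^2+R^2)=32\pi^2\chi(M)$$
then gives $\int_0^T\!\int|Rm|^2\le CT$.

In case (b) we use Simon's quotient $f=|E|^2/w$, where $w=1+S$ (see [S], and [LS] for integral bounds on $R$). From $\partial_sE=\Delta_LE-E$, with $\Delta_L$ the Lichnerowicz Laplacian, we get
$$\square|E|^2\le-2|\nabla E|^2+C(|Rm|+1)|E|^2 .$$
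Together with (1.1), this gives
$$\square f\le-\frac2w\Big|\nabla E-\frac{\nabla w}w\otimes E\Big|^2-2f^2+C(|Rm|+1)f .$$
Since $n/2-1\ge1$ and $S\ge0$, Young's inequality yields
$$\frac d{ds}\int f^{n/2-1}\le-\int f^{n/2}+C\int(|Rm|^{n/2}+1).$$
Define $p'>n/2$ by $2/p'=2/n+1/q$. Then $|E|^{p'}\le f^{n/2}+w^q$, so $\int(|Rm|^{n/2}+|E|^{p'})$ is bounded in the mean. It is therefore bounded on a set of times of infinite measure. By (1.2) we can choose the $s_j$ in this set.

**Step 2.** Fix $p\in(n/2,p')$. By (1.5), $\int|E|^p\,dv_{g_j}\to0$. Proposition 1.3(b) bounds $\operatorname{Vol}\{\hat r<\lambda\}$ by a constant times $\lambda^n$, uniformly in $j$. Since $n>2$, Theorem 1.4 gives $\operatorname{Vol}(X)=\tilde V_\infty$.

**Step 3.** It remains to study the completion $\bar X_0$ of a component $X_0$ of $X$. Fix $x_0\in X_0$ and $D>0$. In this step constants may depend on $x_0$, $D$ and the flow.

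Insert $|Rc|\le|E|+C$ in (1.4). For a small fixed $\lambda$ and all $\rho\le\lambda$, we get
$$\operatorname{Vol}B(y,\lambda)\le C(\lambda/\rho)^n\operatorname{Vol}B(y,\rho)+o(1)\qquad\text{as }j\to\infty.$$
Apply this along a chain of balls starting at $\Phi_j(x_0)$ to get a lower volume bound. Letting the inner radius tend to zero in (1.4) gives an upper bound. Thus, for large $j$,
$$c\rho^n\le\operatorname{Vol}B(y,\rho)\le C\rho^n,\qquad y\in B(\Phi_j(x_0),2D),\quad\rho\le\lambda .$$
By Proposition 1.3(a) and Lemma 2.1(c) below, there is $\epsilon_2>0$ such that, for small $\rho$,
$$\int_{B(y,\rho)}|Rm|^{n/2}\le\epsilon_2\quad\Longrightarrow\quad r(y)\ge c\rho. \tag{1.6}$$

Pass to a pointed Gromov–Hausdorff limit $Z$, and to a weak limit $\mu$ of the measures $|Rm|^{n/2}dv$. The maps $\Phi_j$ subconverge to a 1-Lipschitz map $\pi:\bar X_0\to Z$ that is locally injective on $X_0$. Let $\Sigma$ be the finite set of atoms of $\mu$ of mass at least $\epsilon_2/2$.

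By (1.3) and (1.6), a point of $\bar X_0\setminus X_0$ within distance $D$ of $x_0$ is mapped into $\Sigma$. Suppose $w_1,\dots,w_N$ are distinct such points over one $z\in\Sigma$. Each $w_l$ is the endpoint of a path in $X_0$. So for all small $\rho$ there are $y_l\in X_0$ with $d(\pi(y_l),z)=\rho$, and $y_l\to w_l$ as $\rho\to0$.

The $\mu$-measure of a small punctured ball about $z$ is small. Hence, by (1.3) and (1.6), the balls $B(y_l,c\rho)$ are precompact in $X_0$, and their volumes are at least $c'\rho^n$. They are disjoint for small $\rho$, and $\Phi_j$ maps all of them into one ball of radius $3\rho$. Therefore $N\le C/c'$, which proves local finiteness.

In case (a), $\mu$ has no atoms, so $X$ is complete. The convergence is smooth by Shi's estimates. ∎

## §2 Counting short loops

In this section we prove Theorem 1.2. We rescale so that the charts have size $1000$. The numerical radii below only serve to leave room.

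Let $\varphi$ be a chart of size $1000$ at $x$, and let $d$ be the distance of the pulled back metric. A path in $M$ lifts through $\varphi$ as long as its length keeps the lift inside the chart. Let $G$ be the finite set of *deck transformations*, that is, continuous maps $\gamma:B_{20}\to B_{100}$ with $\varphi\circ\gamma=\varphi$.

Deck transformations are local isometries, and two that agree at a point are equal. Lifting segments shows that any two points of $B_{20}$ with the same image are related by exactly one of them. In particular, products and inverses of elements that move the origin only a little extend to elements of $G$. The components of $\gamma$ are harmonic, so Schauder estimates bound $G$ in $C^{2,\alpha}(B_{19})$.

Let $m$ be the number of preimages of $x$ in $B_1$, and put $v(x)=\operatorname{Vol}B(x,1)$.

**Lemma 2.1.** *(a) Every point of $M$ has at most $Cm$ preimages in $B_{100}$. For $\rho\le900$, every point of $B(x,\rho)$ has at least $m$ preimages in $B_{1.01\rho+1}$.*

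*(b) $\operatorname{Vol}B(x,900)\le C/m$, and $\operatorname{Vol}B(z,\frac12)\ge c/m$ for $z\in B(x,5)$.*

*(c) $r(x)\ge c\,v(x)$.*

*Proof.* (a) For the lower bound, lift a minimizing segment from $x$, starting at each of the $m$ preimages. For the upper bound, lifting a segment back to $x$ reduces us to counting preimages of $x$ in $B_{210}$. Cover $B_{210}$ by $C$ balls of radius $1/4$. If one of them contains a preimage $y$, lift it so that $y$ goes to the origin. This maps the preimages in that ball injectively into $B_1$.

(b) This follows from (a). Note that (a) and (b) use only the $L^\infty$ bound on $g-g_0$.

(c) Suppose two points of $B_{a/m}$ have the same image, where $a$ is small. The corresponding $\gamma\ne\mathrm{id}$ moves the origin by at most $3a/m$. Thus $\gamma^i(0)\in B_{5a}$ for $0\le i\le m$. Two of these points coincide, so $\gamma^k=\mathrm{id}$ for some $k\le m$.

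The function $\sum_{i<k}|\gamma^i(z)|^2$ is $\gamma$-invariant. By the $C^2$ bound on $G$, it is strictly convex on a ball of fixed size, and for small $a$ its minimum there lies near the origin. The minimum point is fixed by $\gamma$, a contradiction. Hence $r(x)\ge a/m\ge c\,v(x)$. ∎

We now define the counting function. Fix $\delta\in(0,1]$ and an integer $L$. For $y\in B_{10}$ put
$$\|\gamma\|_y=\sup\{d(z,\gamma z):d(y,z)\le\delta\}.$$
List the numbers $\|\gamma\|_y$, $\gamma\ne\mathrm{id}$, with multiplicity as $\ell_1(y)\le\ell_2(y)\le\cdots$, and set
$$F=\frac1L\sum_{i=1}^L\log\ell_{2^i}. \tag{2.1}$$

Suppose that points in two charts, or in the same chart, have the same image. Lifting gives an isometry over $M$ between the balls of radius $5$ about them, and it matches the deck transformations of norm at most $1$. So wherever $\ell_{2^L}\le1$, *the function $F$ descends to a continuous function on $M$ that does not depend on the chart.*

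We first study an infinitesimal model. Let $\mathcal K$ be the set of pairs $(g,\mathfrak a)$ of the following kind.

- $g$ is a metric in harmonic coordinates on $B_{100}$, with $\|g-g_0\|_\infty+\|\partial^2g\|_p\le10^{-3}$ and $Rc=-\kappa g$ for some $\kappa\in[0,1]$.
- $\mathfrak a\ne0$ is an abelian Lie algebra of Killing fields on $B_{15}$.

Give $\mathfrak a$ the Euclidean norm $|Y|_*^2=|Y(0)|^2+|\nabla Y(0)|^2$. The set $\mathcal K$ is compact under locally smooth convergence of $g$ and of an orthonormal basis $Y_1,\dots,Y_k$ of $\mathfrak a$.

For $y\in B_{10}$ let $\|Y\|_y=\sup_{B(y,\delta)}|Y|$. By compactness,
$$C_\delta^{-1}|Y|_*\le\|Y\|_y\le C|Y|_*. \tag{2.2}$$
With $\omega_k$ the volume of the Euclidean unit $k$-ball, define
$$h_{\mathfrak a}=\log|Y_1\wedge\dots\wedge Y_k|,\qquad h^\delta_{\mathfrak a}(y)=\log\frac{\omega_k}{\operatorname{Vol}\{Y\in\mathfrak a:\|Y\|_y\le1\}} .$$

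**Lemma 2.2.** *We have $\Delta h_{\mathfrak a}\ge k\kappa$ in the sense of distributions, and $\|h_{\mathfrak a}\|_{L^{n/(n-1)}(B_{10})}\le C$. As $\delta\to0$, $h^\delta_{\mathfrak a}-h_{\mathfrak a}\to0$ in $L^1(B_{10})$, uniformly on $\mathcal K$.*

*Proof.* We first show that $h=h_{\mathfrak a}$ is finite on an open dense set. Every open set contains a smaller one on which some of the fields, say $Y_1,\dots,Y_l$, form a pointwise basis of the span of $\mathfrak a$. There, write any $Y\in\mathfrak a$ as $\sum f^aY_a$. Commutativity gives $Y_bf^a=0$. The Killing equation, evaluated on $Y_b$ and an arbitrary vector, then gives $\sum_a\langle Y_a,Y_b\rangle\,df^a=0$. So the $f^a$ are constant, and $l=k$.

At a point where $h$ is finite, make a constant change of basis so that the $Y_a$ are orthonormal there. Let $P$ be the projection onto their orthogonal complement. We have
$$\tfrac12\Delta|Y_a|^2=|\nabla Y_a|^2+\kappa,\qquad\nabla\langle Y_a,Y_b\rangle=-2\nabla_{Y_b}Y_a .$$
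The last vector is orthogonal to every $Y_c$. Since $h=\frac12\log\det\langle Y_a,Y_b\rangle$ up to a constant, we obtain the Bochner formula
$$\Delta h=k\kappa+\sum_a|\nabla Y_a|^2-2\sum_{a,b}|\nabla_{Y_b}Y_a|^2=k\kappa+\sum_a|P(\nabla Y_a)P|^2\ge k\kappa .$$
To extend this across $\{h=-\infty\}$, solve $\Delta u=k\kappa$ locally. The functions $\max(h-u,-N)$ are subharmonic and decrease to $h-u$.

By compactness of $\mathcal K$, we have $h\le C$ on $B_{12}$ and $\sup_{B_1}h\ge-C$. The weak Harnack inequality for $C-h$ gives the integral bound.

Finally, $h\le h^\delta_{\mathfrak a}\le C$, and $|Y(y)|\le\|Y\|_y\le|Y(y)|+C\delta|Y|_*$. Where $h(y)\ge-N$ we have $|Y(y)|\ge ce^{-N}|Y|_*$, and hence $h^\delta_{\mathfrak a}-h\le Ce^N\delta$. The set $\{h<-N\}$ contributes uniformly little to the $L^1$ norm, by the integral bound. ∎

For a lattice $\Lambda\subset\mathfrak a$, let $\ell_N^\Lambda(y)$ be the $N$-th smallest value of $\|Y\|_y$ on $\Lambda\setminus\{0\}$. Define $F^\Lambda$ from these by (2.1).

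**Lemma 2.3.** *Given $\epsilon>0$, there are $\delta$ and $L$ with the following property. For every $(g,\mathfrak a)\in\mathcal K$ and every lattice $\Lambda\subset\mathfrak a$, there are a constant $a$ and a function $H$ on $B_{10}$ such that*
$$\Delta H\ge\kappa/2,\qquad\|H\|_{L^{n/(n-1)}}\le C,\qquad\|F^\Lambda-a-H\|_{L^1}\le\epsilon .$$

*Proof.* Choose $\delta$ so that $\|h^\delta_{\mathfrak a}-h_{\mathfrak a}\|_{L^1}\le\epsilon/3$ on $\mathcal K$. By (2.2),
$$|\log\ell_N^\Lambda(y)-\log\ell_N^\Lambda(0)|\le C'_\delta\qquad\text{for all }N. \tag{2.3}$$
Let $\mu_1\le\dots\le\mu_k$ be the successive minima of $\Lambda$ for $|\cdot|_*$, and put $\mu_{k+1}=\infty$. Let $A$ be large. Say that $N$ *has rank $l$* if
$$A\mu_l\le\ell_N^\Lambda(0)\le\mu_{l+1}/A .$$

Suppose $N$ has rank $l$, and let $\mathfrak a_l$ be the $l$-dimensional span of the lattice vectors with $|Y|_*\le\mu_l$. All lattice vectors with $\|Y\|_y\le2\ell^\Lambda_N(y)$ lie in $\mathfrak a_l$. The lattice $\Lambda\cap\mathfrak a_l$ has a fundamental domain of diameter at most $l\mu_l$. So for $\rho$ within a factor $2$ of $\ell_N^\Lambda(y)$,
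$$\#\{Y\in\Lambda:\|Y\|_y\le\rho\}=(1+o(1))\,\frac{\omega_l\,\rho^l\exp(-h^\delta_{\mathfrak a_l}(y))}{\operatorname{covol}(\Lambda\cap\mathfrak a_l)} .$$
Here $o(1)\to0$ as $A\to\infty$, at a rate independent of $g$, $\Lambda$, $N$ and $y$. It follows that
$$\log\ell^\Lambda_N=\tfrac1l\,h^\delta_{\mathfrak a_l}+\text{const}+o(1).$$
Fix $A$ so that this error has $L^1$ norm at most $\epsilon/3$.

If $N$ has no rank, then $\ell^\Lambda_N(0)\in[\mu_l/A,A\mu_l]$ for some $l$. By a packing argument, doubling the radius of a $\|\cdot\|_0$-ball about zero multiplies the number of lattice points in it by at most $5^k$. Hence at most $C(n,A)$ powers of $2$ have no rank.

Let
$$H=\frac1L\sum_i\frac1{l(i)}\,h_{\mathfrak a_{l(i)}},$$
summed over those $i\le L$ for which $2^i$ has a rank $l(i)$. For large $L$ these are at least half of the indices, and by (2.3) the others contribute at most $\epsilon/3$, up to a constant. Lemma 2.2 finishes the proof. ∎

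Next we pass from the model to collapsed charts.

**Proposition 2.4.** *Given $\kappa,\epsilon\in(0,1]$, there are $\delta$, $L$ and $\eta_0>0$ with the following property. Put $\mathcal B=\{|Rc+\kappa g|>\eta_0\}$, and suppose that $x$ has a chart of size $1000$ and satisfies*
$$v(x)\le\eta_0,\qquad\operatorname{Vol}(\mathcal B\cap B(x,101))\le\eta_0\,v(x). \tag{2.4}$$
*Then $\ell_{2^L}\le1$ on $B_{10}$, and $\int_{B_{10}}|F-a|\le C$ for some constant $a$. Moreover, for all $0\le\theta\in C_c^\infty(B_9)$,*
$$\int F\,\Delta\theta\ge\frac\kappa2\int\theta-\epsilon\sup|\Delta\theta|. \tag{2.5}$$

It is important that $C$ does not depend on $\kappa$ or $\epsilon$.

*Proof.* Take $\delta$ and $L$ from Lemma 2.3 with $\epsilon/2$ in place of $\epsilon$. Suppose the conclusion fails for a sequence of charts with $\eta_0\to0$. By Lemma 2.1, $m_j\to\infty$ and $Rc+\kappa g_j\to0$ in measure on $B_{100}$. After passing to a subsequence, $g_j$ converges there to a smooth metric $g$ with $Rc=-\kappa g$. Limits of deck transformations are local isometries of $g$. Such a limit is the identity if it is the identity on some open set.

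**Step 1.** There is $C'$ such that, for large $j$,
$$\|\gamma-\mathrm{id}\|_{C^{2,\alpha}(B_{16})}\le C'\|\gamma\|_y\qquad\text{for all }\gamma\in G_j,\ y\in B_{10}. \tag{2.6}$$

Otherwise there are $\gamma=\gamma_j\ne\mathrm{id}$ and $y=y_j$ for which the ratio of the two norms tends to infinity. Then $\|\gamma\|_y\to0$, so $\gamma\to\mathrm{id}$ in $C^1(B_{19})$.

We use an escape time, as in Gleason's treatment of groups without small subgroups. Let $k$ be the first exponent with $\|\gamma^k-\mathrm{id}\|_{C^1(B_{18})}>1/10$. For $z\in B_{17}$ and $i<k$, the vector $\gamma^i(\gamma z)-\gamma^i(z)$ differs from $\gamma z-z$ by at most $|\gamma z-z|/10$. Summing gives
$$\tfrac9{10}\,i\,|\gamma z-z|\le|\gamma^iz-z|\le\tfrac{11}{10}\,i\,|\gamma z-z|,\qquad i\le k .$$
Thus $k$ is finite, and $k\sup_{B_{17}}|\gamma-\mathrm{id}|\le C$.

No subsequence of the maps $\gamma^k$ tends to the identity. So $\|\gamma^k\|_y$ is bounded below, and therefore so is $k\|\gamma\|_y$. This bounds $\sup_{B_{17}}|\gamma-\mathrm{id}|$ by a multiple of $\|\gamma\|_y$. The components of $\gamma-\mathrm{id}$ are harmonic, so the Schauder estimate gives a contradiction.

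**Step 2.** Since $m_j\to\infty$, there are distinct $\gamma,\gamma'\in G_j$ with $\gamma(0),\gamma'(0)\in B_1$ whose uniform distance on $B_{19}$ tends to zero. Applying (2.6) to $\gamma^{-1}\gamma'$, we get
$$\tau_j:=\min_{\gamma\ne\mathrm{id}}\ \sup_{B_{15}}|\gamma-\mathrm{id}|\to0 .$$
Consider the sets of vector fields $\Lambda_j=\{(\gamma-\mathrm{id})/\tau_j:\gamma\in G_j\}$. By (2.6), any sequence of their elements that is bounded in $C^0(B_{15})$ is precompact in $C^2(\bar B_{15})$. After passing to a subsequence, the sets $\Lambda_j$ converge to a set $\Lambda\ne\{0\}$.

Let $\gamma_j$ and $\gamma_j'$ give the limits $Y$ and $Y'$. We note three facts.

- The product $\gamma_j\gamma_j'$ gives $Y+Y'$, and $\gamma_j^{-1}$ gives $-Y$. So $\Lambda$ is a group. If $\gamma_j\ne\gamma_j'$, then $\sup|Y-Y'|\ge1$.
- For small $t$, the iterates $\gamma_j^{\lfloor t/\tau_j\rfloor}$ converge locally to the flow of $Y$. So $Y$ is a Killing field.
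- The commutator of $\gamma_j$ and $\gamma_j'$ has $\|\cdot\|_0=O(\tau_j^2)$. By (2.6) and the minimality of $\tau_j$, it is the identity. Dividing $\gamma_j\gamma_j'-\gamma_j'\gamma_j=0$ by $\tau_j^2$ gives $[Y,Y']=0$.

Hence $\Lambda$ is a lattice in its span $\mathfrak a$, and $(g,\mathfrak a)\in\mathcal K$. On bounded sets, each element of $\Lambda$ is approached by exactly one element of $\Lambda_j$. Also $d(z,\gamma_jz)/\tau_j\to|Y(z)|$ uniformly. Therefore $\ell_N/\tau_j\to\ell_N^\Lambda$ uniformly on $B_{10}$ for each $N$, and
$$F_j-\log\tau_j\to F^\Lambda\quad\text{uniformly on }B_{10}.$$
With Lemma 2.3, this proves the first two assertions for large $j$.

**Step 3.** Suppose $\theta_j$ violates (2.5), and normalize it so that $\sup|\Delta\theta_j|=1$. Then $\theta_j$ is bounded in $W^{2,n}$. It subconverges weakly to some $\theta\ge0$ supported in $\bar B_9$, and $\Delta\theta_j\to\Delta\theta$ weakly-$*$ in $L^\infty$. Constants may be subtracted from $F_j$ without changing the left side of (2.5). So Lemma 2.3 gives
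$$\lim_j\int F_j\,\Delta\theta_j=\int(F^\Lambda-a)\,\Delta\theta\ge\frac\kappa2\int\theta-\frac\epsilon2 .$$
This is a contradiction. ∎

*Proof of Theorem 1.2.* Multiply the metric by $(2000/\lambda)^2$. The set $\{\hat r<\lambda\}$ becomes $\{\hat r<2000\}$, and $Rc+g/2$ becomes $Rc+\kappa g$ with $\kappa=c\lambda^2$. Apply Proposition 2.4 with error $\epsilon'=c'\kappa$, where $c'$ is a small constant chosen below.

For $\xi\le\eta_0$, let $U$ be the set of points that satisfy $\hat r>1000$, $v\le\xi$ and (2.4). Choose a maximal 1-separated set $\{x_i\}_{i\ge1}$ in $U$, with charts $\varphi_i$ and multiplicities $m_i$. By Lemma 2.1(b), the balls $B(x_i,106)$ have bounded overlap. The function $F$ is defined on the union of the balls $B(x_i,9)$.

Fix $0\le\theta\in C_c^\infty(B_4)$ with $\theta=1$ on $B_3$, and set
$$\zeta_i=m_i^{-1}\varphi_{i*}\theta,\qquad\sigma=\sum_i\zeta_i ,$$
where $\varphi_{i*}$ denotes summation over preimages. By Lemma 2.1(a), $\zeta_i$ is supported in $B(x_i,5)$ and is at least $1$ on $B(x_i,1)$. Since the coordinates are harmonic, $\zeta_i+|\nabla\zeta_i|+|\Delta\zeta_i|\le C$.

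Let $\beta>0$ be a smooth function on $[0,\infty)$ with $\beta(u)=1/u$ for $u\ge1/2$. Put
$$\psi_i=\beta(\sigma)\zeta_i,\qquad\psi_0=1-\sum_{i\ge1}\psi_i .$$
Then $\psi_0$ vanishes near $U$.

The function $m_i\psi_i$ is the push-forward of $\theta\cdot(\beta(\sigma)\circ\varphi_i)$, whose Laplacian is bounded by $C$. Also $\int\psi_i\ge c/m_i$. If $c'$ is small, (2.5) therefore gives $\int_MF\Delta\psi_i\ge c\kappa/m_i$. Summing, and using Lemma 2.1(b), we get
$$c\kappa\operatorname{Vol}(U)\le\sum_{i\ge1}\int_MF\,\Delta\psi_i=\sum_{i\ge1}\int_MF\,(\psi_0\Delta\psi_i-\psi_i\Delta\psi_0).$$
The equality holds because the factors multiplying $F$ add up to $-\Delta\psi_0$ on both sides.

Each function $\psi_0\Delta\psi_i-\psi_i\Delta\psi_0$ is bounded by $C$, is supported in $B(x_i,5)$, and has integral zero. So in the $i$-th term we may subtract from $F$ the constant given by Proposition 2.4. By Lemma 2.1(a), that term is at most $C/m_i$. It vanishes unless $B(x_i,5)$ contains a point $z\notin U$. If there is such a point, then by Lemma 2.1(b) one of the following holds.

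1. $\hat r(z)\le1000$. Then $\hat r<2000$ on $B(x_i,\frac12)$.
2. $v(z)>\xi$. Then $\xi/C_0<v<C_0\xi$ on $B(x_i,\frac12)$, for a constant $C_0=C_0(n)>1$.
3. The second inequality in (2.4) fails at $z$. Then $1/m_i\le C\eta_0^{-1}\operatorname{Vol}(\mathcal B\cap B(x_i,106))$.

The balls $B(x_i,\frac12)$ are disjoint and have volume at least $c/m_i$. The covering argument used for the third case also shows that the points with $\hat r>1000$ at which the second inequality in (2.4) fails have total volume at most $C\eta_0^{-1}\operatorname{Vol}\mathcal B$. Altogether,
$$\operatorname{Vol}\{\hat r>1000,\ v\le\xi\}\le\frac C\kappa\Big(\operatorname{Vol}\{\hat r<2000\}+\operatorname{Vol}\{\xi/C_0<v<C_0\xi\}+\frac{\operatorname{Vol}\mathcal B}{\eta_0}\Big).$$

For $\xi=C_0^{-2l}\eta_0$, $l=1,\dots,N$, the sets $\{\xi/C_0<v<C_0\xi\}$ are disjoint. So one of them has volume at most $\operatorname{Vol}(M)/N$. Use that value of $\xi$, with $N=\lceil C/\kappa\epsilon\rceil$. By Lemma 2.1(c), every point with $\hat r>1000$ and $v>\xi$ has $r\ge cC_0^{-2N}\eta_0$. Scaling back, we obtain the theorem for all sufficiently small $\eta$. ∎

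## §3 Curvature integrals and local covers

We now prove Proposition 1.3. Estimates of the type in part (a) go back to Yang's local Ricci flow [Y]. We give a direct proof, which combines Anderson's blowup argument [A] with a smoothing of local covers in the spirit of [PWY].

*Proof of Proposition 1.3(a).* Scale to $\lambda=1$. Suppose there is a sequence $(M_j,g_j,x_j)$ with $\epsilon_1\to0$ and $\hat r(x_j)\to0$. Applying (1.4) first at $x_j$ and then at $z$, we get
$$\operatorname{Vol}B(z,\rho)\ge c\rho^n\operatorname{Vol}B(x_j,1),\qquad z\in B(x_j,\tfrac14),\quad\rho\le\tfrac12. \tag{3.1}$$
Choose $y_j\in B(x_j,\frac14)$ to minimize $\hat r(y)/(\frac14-d(x_j,y))$, and rescale so that $\hat r(y_j)=1$. Then $\hat r\ge1/2$ on balls about $y_j$ whose radii tend to infinity.

By (3.1) and Lemma 2.1, in charts of a fixed small size centered in these balls, we have
$$Rc\to0\ \text{ in }L^p,\qquad Rm\to0\ \text{ in }L^{n/2}.$$
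So the limit metrics in these charts are flat.

Call a sequence of metrics *$k$-flat* if there is $\rho>0$ with the following property. For each $D$, every point of $B(y_j,D)$ is the center of a harmonic local diffeomorphism $B_\rho\to M_j$ in which the metric tends to $g_0$ in $C^{k,\alpha}$, uniformly in the point.

Our sequence is $0$-flat. To see this, take Euclidean coordinates for a flat limit, and solve the Dirichlet problem for $g_j$ with these as boundary values. The solutions converge to the Euclidean coordinates in $C^{1,\alpha}$.

**Claim.** If $g_j$ is $k$-flat, then there are $(k+1)$-flat metrics $g_j'$, defined on balls about $y_j$ whose radii tend to infinity, such that $g_j'-g_j\to0$ in $C^\alpha$.

Rescale so that $\rho=1000$. Take a maximal 1-separated set, with maps $\varphi_i$ and multiplicities $m_i$. With $\theta$ as in §2, put
$$g'=\frac{\sum_im_i^{-1}\varphi_{i*}(\theta g_0)}{\sum_im_i^{-1}\varphi_{i*}\theta}.$$
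On $B_{10}$ in any one of the charts, this reads $g'=\sum_\tau w_\tau\,\tau^*g_0$. Here $\tau$ runs over the lifts $B_{20}\to B_{100}$ of that chart through the nearby $\varphi_i$, and the weights satisfy $w_\tau\ge0$ and $\sum w_\tau=1$.

Each $\tau$ is a local isometry for metrics that tend to $g_0$. So it is uniformly close to a Euclidean isometry. Its difference from that isometry solves $g^{ab}\partial_a\partial_bu=0$, and hence tends to zero in $C^{k+2,\alpha}(B_{10})$. Lemma 2.1(a) and the bounded overlap of the charts give $\sum\|w_\tau\|_{C^{k+1,\alpha}}\le C$.

It follows that $g'\to g_0$ in $C^{k+1,\alpha}$. A further Dirichlet problem gives $g'$-harmonic coordinates that are $C^{k+2,\alpha}$-close to the old ones. This proves the claim.

Three applications of the claim produce 3-flat metrics $g_j^*$ with $g_j^*-g_j\to0$ in $C^\alpha$. The curvature of $g_j^*$ and its first derivative tend to zero. So the exponential map of $g_j^*$ at $y_j$ is a local diffeomorphism on $B_5$. It is bounded in $C^2$ in the small charts, and it pulls $g_j^*$ back to metrics that tend to $g_0$ in $C^1$. Hence it pulls $g_j$ back to metrics that tend to $g_0$ in $C^\alpha$.

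Solving the Dirichlet problem once more, we obtain harmonic local diffeomorphisms $B_3\to M_j$, centered at $y_j$, in which $u=g_j-g_0$ tends to zero uniformly. Also $Rc\to0$ in $L^p(B_3)$, because $B_3$ is covered by a bounded number of small balls that lift to the original charts.

In harmonic coordinates,
$$g^{ab}\partial_a\partial_bu=-2Rc+O(|\partial u|^2).$$
The interpolation inequality $\|\partial u\|_{L^{2p}}^2\le C\|u\|_{L^\infty}\|u\|_{W^{2,p}}$ lets us absorb the quadratic term in the interior $L^p$ estimate. We get
$$\|\partial^2u\|_{L^p(B_2)}\le C\big(\|Rc\|_{L^p(B_3)}+\|u\|_{L^\infty(B_3)}\big)\to0 .$$
So $\hat r(y_j)\ge2$ for large $j$, a contradiction. ∎

*Proof of Proposition 1.3(b).* Let $Z$ be the set of points at which the hypothesis of (a) fails, and let $\{x_i\}$ be a maximal $2\lambda$-separated subset of $Z$. The Voronoi cell $T^i$ of $x_i$ is star-shaped and contains $B(x_i,\lambda)$. Distinct cells overlap in sets of measure zero, and the sets $T^i_{2\lambda}$ cover $Z$. By (1.4),
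$$\operatorname{Vol}T^i_{2\lambda}\le C\operatorname{Vol}B(x_i,\lambda)+C\int_{T^i}Q\le C\int_{T^i}Q .$$
Summing over $i$ gives $\operatorname{Vol}Z\le C\int_MQ$. By (a), $Z$ contains $\{\hat r<c\lambda\}$. ∎
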